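\documentclass[12pt]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{microtype}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\bfY}{\mathbf{Y}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\from}{\colon}
\newcommand{\bdy}{\partial}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\base}{\operatorname{base}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Lk}{\operatorname{Lk}}
\renewcommand{\setminus}{\smallsetminus}

\newcommand{\cc}{{\sf c}}
\newcommand{\qq}{{\sf q}}
\newcommand{\sA}{{\sf A}}
\newcommand{\sB}{{\sf B}}
\newcommand{\sC}{{\sf C}}
\newcommand{\sD}{{\sf D}}
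\newcommand{\sK}{{\sf K}}
\newcommand{\sL}{{\sf L}}
\newcommand{\sN}{{\sf N}}
\newcommand{\sR}{{\sf R}}
\newcommand{\shell}{{\sf s}}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{ThmMain}{Theorem~\ref{Thm:Main}}
\newtheorem*{ThmMarkings}{Theorem~\ref{Thm:Markings}}
\newtheorem*{ThmInduced}{Theorem~\ref{Thm:Induced}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{claim*}{Claim}

\begin{document}

\title{Curve complexes are coarsely co-Hopfian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For surfaces of complexity at least two, any coarse embedding of one
curve complex into another of no larger dimension is bounded distance
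from a simplicial isomorphism.  In particular, a quasi-isometric
embedding of such a curve complex into itself is a quasi-isometry.
Coarse embeddings between the corresponding mapping class groups are
likewise quasi-isometries.
\end{abstract}

\maketitle

\section{Introduction}

Harvey's {\em curve complex}~\cite{Harvey} records which simple closed
curves in a surface can be made disjoint.  This is enough to recover
the symmetries of the surface: by work of Ivanov, Korkmaz and
Luo~\cite{Ivanov, Korkmaz, Luo}, automorphisms of the complex almost
always come from homeomorphisms.  Rafi and Schleimer~\cite{RS11} showed
that the large-scale geometry already suffices: quasi-isometries of the
complex lie near automorphisms.

They also posed the problem of classifying the quasi-isometric
{\em embeddings} between curve complexes~\cite[Problem~1.1]{RS09}.  We
solve this problem when the target is no more complex than the source.
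In fact a much weaker hypothesis on the map is enough.

Surfaces here are compact, connected and orientable.  If $S = S_{g,b}$
has genus $g$ and $b$ boundary components then its {\em complexity} is
$\xi(S) = 3g - 3 + b$.  We write $\calC(S)$ for the curve complex and
$\MCG(S)$ for the mapping class group.

Call a map between the vertex sets of two connected graphs {\em
regular} if it is Lipschitz and there is a function $\sN$ so that the
preimage of any ball of radius $r$ is a union of at most $\sN(r)$ sets,
each of diameter at most $\sN(r)$.  If one set always suffices then the
map is a {\em coarse embedding}.  Quasi-isometric embeddings are coarse
embeddings.  For graphs of bounded valence, regular maps are those of
Benjamini, Schramm and Tim\'ar~\cite{BST}.  We prove:

\begin{ThmMain}
Suppose that $2 \leq \xi(\Sigma) \leq \xi(S)$.  Then every regular map
$\phi \from \calC(S) \to \calC(\Sigma)$ is bounded distance from a
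simplicial isomorphism.  The bound depends only on the two surfaces,
the Lipschitz constant of $\phi$, and the function $\sN$.
\end{ThmMain}

The main theorem of~\cite{RS11} is the case where $S = \Sigma$ and
$\phi$ is a quasi-isometry.  As far as we know, Theorem~\ref{Thm:Main}
is new even for quasi-isometric embeddings of $\calC(S)$ into itself.

Most of our work goes into the analogous statement for the {\em marking
complex} $\calM(S)$, a graph of bounded valence quasi-isometric to
$\MCG(S)$.

\begin{ThmMarkings}
Suppose that $2 \leq \xi(\Sigma) \leq \xi(S)$ and that $f \from
\calM(S) \to \calM(\Sigma)$ is regular.  Then $f$ is a quasi-isometry
and $\calC(S)$ is isomorphic to $\calC(\Sigma)$.  If neither surface is
$S_{1,2}$, and $\{S, \Sigma\} \neq \{S_{0,6}, S_2\}$, then $f$ is
bounded distance from the map induced by a homeomorphism $S \to
\Sigma$.
\end{ThmMarkings}

The isomorphisms between curve complexes are known
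(Theorem~\ref{Thm:IKL}), so the two theorems give:

\begin{corollary}
\label{Cor:Order}
Suppose that $\xi(S), \xi(\Sigma) \geq 2$ and that there is a regular
map $\calC(S) \to \calC(\Sigma)$ or $\MCG(S) \to \MCG(\Sigma)$.  Then
one of the following holds:
\begin{itemize}
\item $\xi(S) < \xi(\Sigma)$,
\item $S$ is homeomorphic to $\Sigma$, or
\item $\{S, \Sigma\}$ is $\{S_{0,5}, S_{1,2}\}$ or $\{S_{0,6}, S_2\}$.
\end{itemize}
In the last two cases the map is a quasi-isometry. \qed
\end{corollary}

Here is an application.  Hagen and Sisto~\cite[Section~1]{HagenSisto}
show that $\MCG(S_{g-1,4})$ does not coarsely embed in $\MCG(S_g)$,
observe that $\MCG(S_{g-1,2})$ does, and leave open the case of
$S_{g-1,3}$.  Since $\xi(S_{g-1,3}) = \xi(S_g)$,
Corollary~\ref{Cor:Order} shows that there is no such embedding for any
$g \geq 2$.

Neither inequality in Theorem~\ref{Thm:Main} can be relaxed.  The
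conclusion fails in complexity one, already for
quasi-isometries~\cite[Section~1]{RS11}.  It also fails with
$\xi(\Sigma) = \xi(S) + 1$: for $g \geq 2$ there are uncountably many
isometric embeddings of $\calC(S_g)$ into
$\calC(S_{g,1})$~\cite{RS09}.  Nor is it enough to assume that $\phi$
is Lipschitz and that preimages of bounded sets are bounded.  For, if
$\gamma$ is a geodesic ray and $a_0$ is a curve, then $a \mapsto
\gamma(d_S(a, a_0))$ has both properties.

We do not classify embeddings when $\xi(\Sigma) > \xi(S)$.  In that
range we do not know if a quasi-isometric embedding of curve complexes
must lie near a simplicial map.

\begin{remark}
For quasi-isometries, Theorem~\ref{Thm:Markings} is due to Behrstock,
Kleiner, Minsky and Mosher~\cite{BKMM} and to
Hamenst\"adt~\cite{Hamenstadt}.  Bowditch~\cite{Bowditch18} extended it
to quasi-isometric embeddings, apart from a few cases of low
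complexity.  We use none of these results.  For coarse embeddings,
Bensaid~\cite{Bensaid} and Hagen and Sisto~\cite{HagenSisto} give
obstructions in terms of rank.  The algebraic co-Hopf property is due
to Ivanov and McCarthy~\cite{IvanovMcCarthy}, and
Gurieva~\cite{Gurieva} has recently proved a version for measurable
embeddings.  Her theorem concerns measure-preserving couplings, which a
coarse embedding of a non-amenable group need not provide.
\end{remark}

\subsection*{Outline of the paper}
As in~\cite{RS11}, we pass from curves to markings.

\begin{ThmInduced}
Suppose that $\xi(S), \xi(\Sigma) \geq 2$ and that $\phi \from \calC(S)
\to \calC(\Sigma)$ is regular.  Then there is a regular map $\Phi \from
\calM(S) \to \calM(\Sigma)$ so that $d_\Sigma(\Phi(m), \phi(a))$ is
bounded, over all markings $m$ and all $a \in \base(m)$.
\end{ThmInduced}

For a quasi-isometric embedding $\phi$, Rafi and Schleimer construct a
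Lipschitz map $\Phi$ using the Gromov boundary.  A coarse embedding
need not extend to the boundary, so our construction is different, but
it rests on their theorem that shells in $\calC(S)$ are connected.
Even when $\phi$ is a quasi-isometric embedding, neither construction
gives a lower bound on distances under $\Phi$.  So Bowditch's theorem
does not apply, and we need Theorem~\ref{Thm:Markings} for regular
maps.

The proof of that theorem begins, in Section~\ref{Sec:Trees}, with
regular maps from a product of trees to $\calM(\Sigma)$.  Exponential
growth forces such a map to be undistorted in most directions, even
after projecting to the pants graph.  This idea appears in the work of
Hagen and Sisto~\cite{HagenSisto}, building on Hume and
Sisto~\cite{HumeSisto}.  We use it, through a random choice of tripods,
to show that two such maps of top rank which are at finite distance are
{\em uniformly} close in the pants graph.

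In Section~\ref{Sec:Flats} we apply this to multicurves cutting $S$
into as many non-trivial pieces as possible, and find that their twist
flats are sent to twist flats.  These multicurves also play a central
part in~\cite{Bowditch20, Kida, Gurieva}.  In Section~\ref{Sec:Twists}
a count of lattice points isolates single Dehn twists.  This gives an
edge-preserving map of curve complexes, which must be an isomorphism
(Appendix~\ref{App:Edge}).  The passage from twists to a map of curve
complexes follows the pattern of~\cite{Bowditch18, Gurieva}.

\section{Background}

Throughout, $\calB(x, r)$ is the closed ball of radius $r$ about $x$.
A map between graphs of bounded valence is {\em $\sL$--regular} if it
is $\sL$--Lipschitz and at most $\sL$--to--one.  Such a map is regular,
and every regular map between such graphs is $\sL$--regular for some
$\sL$.

\subsection*{Curves and markings}
A {\em curve} is an isotopy class of essential, non-peripheral simple
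closed curves.  Two curves {\em cross} if they cannot be made disjoint.
A {\em multicurve} is a set, perhaps empty, of curves no two of which
cross.  The non-empty multicurves are the simplices of $\calC(S)$.  For
$\xi(S) \geq 2$ the one-skeleton is connected and has infinite
diameter~\cite{MM99}; its metric is $d_S$.

\begin{theorem}[\cite{Ivanov, Korkmaz, Luo}]
\label{Thm:IKL}
Suppose that $\xi(S) \geq 2$.  If $\calC(S)$ and $\calC(\Sigma)$ are
isomorphic then $S$ and $\Sigma$ are homeomorphic, or $\{S, \Sigma\}$
is $\{S_{0,5}, S_{1,2}\}$ or $\{S_{0,6}, S_2\}$.  Both of these pairs
have isomorphic curve complexes.  If $S \neq S_{1,2}$ then every
automorphism of $\calC(S)$ is induced by a homeomorphism. \qed
\end{theorem}

By a {\em marking} we mean a complete clean marking, as
in~\cite{MM00}.  It consists of a pants decomposition $\base(m)$ and,
for each base curve, a {\em transversal} which crosses that curve
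minimally and crosses no other base curve.  Edges of $\calM(S)$ are
twist and flip moves; a flip makes a transversal into a base curve.
The map $\base$ from $\calM(S)$ to the pants graph $\calP(S)$ is
$1$--Lipschitz.  We write $d_\calM(m, m')$ for distance in $\calM(S)$
and $d_\calP(m, m')$ for the distance between the bases.

The action of $\MCG(S)$ on $\calM(S)$ has finitely many orbits and
finite stabilizers.  When we make an auxiliary choice for each marking,
we make it for one marking in each orbit and then translate.  The
resulting constants do not depend on the marking.

For a multicurve $\sigma$, let $\calM(\sigma)$ be the set of markings
whose base contains $\sigma$.  Let $\Tw(\sigma) \cong \ZZ^{|\sigma|}$
be the group generated by the Dehn twists $T_a$, for $a \in \sigma$.
It acts freely on $\calM(\sigma)$.  We call its orbits {\em twist
flats}.  If $|t|$ is the word length of $t \in \Tw(\sigma)$ then
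$d_\calM(m, tm) = O(|t|)$, uniformly for $m \in \calM(\sigma)$.

\subsection*{Subsurface projection}
A {\em domain} in $\Sigma$ is an isotopy class of connected essential
subsurfaces, either of positive complexity or annular with core a
curve.  We allow $\Sigma$ itself.  A curve {\em cuts} a domain $Z$ if
it cannot be isotoped off $Z$; otherwise it {\em misses} $Z$.  Any
marking, and any curve cutting $Z$, has a {\em projection} $\pi_Z$ to
$\calC(Z)$~\cite{MM00}.  For a set $X$ of these, $\diam_Z X$ is the
diameter of the union of their projections, and $d_Z(x, y) = \diam_Z
\{x, y\}$.  When $Z$ is the annulus about $\alpha$ we write $d_\alpha$
and $\diam_\alpha$; in this case $\calC(Z)$ is uniformly
quasi-isometric to $\ZZ$.

The constants in this section depend only on the surface, unless we say
otherwise.

\begin{lemma}[\cite{MM00}]
\label{Lem:Lipschitz}
There is $\cc_0$ so that $d_Z(\mu, \nu) \leq \cc_0 (d_\calM(\mu, \nu) +
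1)$ for all markings and domains.  Also, if $\alpha$ cuts $Z$ then
$d_Z(\alpha, \mu) \leq \cc_0$ whenever $\alpha \in \base(\mu)$, and
$d_Z(\alpha, \beta) \leq \cc_0$ whenever $\beta$ cuts $Z$ and does not
cross $\alpha$. \qed
\end{lemma}

\begin{theorem}[Distance estimate~{\cite[Theorem~6.12, Section~8]{MM00}}]
\label{Thm:Distance}
For every sufficiently large $\cc$, the distance $d_\calM(\mu, \nu)$
agrees with the sum of those $d_Z(\mu, \nu)$ that exceed $\cc$, up to
multiplicative and additive errors depending on $\cc$.  The same holds
for distance in the pants graph, summing over non-annular domains
only. \qed
\end{theorem}

For a non-annular domain $W$ there is a uniformly Lipschitz projection
$\calP(\Sigma) \to \calP(W)$ which changes $\pi_Z$ by a bounded amount,
for all non-annular $Z \subseteq W$; see~\cite{Behrstock, BM08}.

\begin{lemma}
\label{Lem:Twisting}
There is $\cc_1$ so that if $d_\alpha(\mu, \nu) > \cc_1$ and $\alpha$
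cuts $Z$ then $d_Z(\mu, \alpha) \leq d_Z(\mu, \nu) + \cc_1$.
\end{lemma}

\begin{proof}
Suppose that $\alpha$ crosses $\bdy Z$.  One of $d_\alpha(\mu, \bdy Z)$
and $d_\alpha(\nu, \bdy Z)$ is large, so Behrstock's
inequality~\cite{Behrstock} bounds one of $d_Z(\mu, \alpha)$ and
$d_Z(\nu, \alpha)$.  Otherwise $\alpha$ is a vertex of $\calC(Z)$.
Then the Bounded Geodesic Image Theorem~\cite[Theorem~3.1]{MM00} forces
a geodesic from $\pi_Z(\mu)$ to $\pi_Z(\nu)$ to pass near $\alpha$.
\end{proof}

\begin{lemma}[Growth]
\label{Lem:Growth}
Suppose that $\calA$ is a set of $j$ curves.  Suppose that $X \subset
\calM(\Sigma)$ has $\diam_Z X \leq \cc$ for all domains $Z$ other than
the annuli about $\calA$.  Then any subset of $X$ of diameter at most
$R$ has $O((R+1)^j)$ elements.  The implied constant depends only on
$\cc$, $j$ and $\Sigma$.
\end{lemma}

\begin{proof}
The projection of the subset to each of the $j$ annuli is covered by
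$O(R+1)$ sets of bounded diameter.  This divides the subset into
$O((R+1)^j)$ parts, each having bounded projection to every domain.
The parts have bounded diameter by Theorem~\ref{Thm:Distance}, and so
have bounded size.
\end{proof}

We need two more constructions of markings.

\begin{theorem}[Masur--Minsky]
\label{Thm:Hierarchy}
There is $\cc_2$ so that any markings $\mu, \nu$ are joined by a
sequence $\mu = \mu_0, \ldots, \mu_N = \nu$ where $d_\calM(\mu_i,
\mu_{i+1}) \leq \cc_2$, where $N \leq \cc_2(d_\calM(\mu, \nu) + 1)$,
and where the base changes at most $\cc_2(d_\calP(\mu, \nu) + 1)$
times. \qed
\end{theorem}

The sequence is a resolution of a hierarchy; see Section~5 and
Theorem~6.10 of~\cite{MM00}.  Its base changes only at steps along
non-annular geodesics of the hierarchy.  Their total length is
comparable to the pants distance; see~\cite[Section~8]{MM00}
and~\cite{Brock}.

\begin{theorem}[Behrstock--Minsky~\cite{BM11}]
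\label{Thm:Centroid}
There is $\cc_3$ so that any markings $\mu_1, \mu_2, \mu_3$ have a {\em
centroid}: a marking $\kappa$ with $d_Z(\kappa, \mu_i) \leq d_Z(\mu_i,
\mu_j) + \cc_3$ for all domains $Z$ and all $i \neq j$. \qed
\end{theorem}

Indeed, they find $\kappa$ projecting near the center of the triangle
spanned by the $\pi_Z(\mu_i)$, for every $Z$.

\subsection*{Shells and acylindricity}
Suppose that $\xi(S) \geq 2$.  The first of the following results
relies on Gabai's theorem~\cite{Gabai} that $\bdy\calC(S)$ is
connected.

\begin{theorem}[Rafi--Schleimer~{\cite[Proposition~4.1]{RS11}}]
\label{Thm:Shell}
There is $\shell$ so that, for any curve $z$ and any $r \geq 0$, the
curves $x$ with $r \leq d_S(z, x) \leq r + \shell$ span a connected
subgraph of $\calC(S)$. \qed
\end{theorem}

\begin{theorem}[Bowditch~\cite{Bowditch08}]
\label{Thm:Acyl}
For every $r$ there is $R$ so that, if $d_S(a, b) \geq R$, then at most
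$R$ mapping classes move both $a$ and $b$ a distance at most $r$. \qed
\end{theorem}

\subsection*{Rank}
Define $k(S) = \lfloor (\xi(S) + 1)/2 \rfloor$.

\begin{theorem}
\label{Thm:Cone}
Suppose that $\xi(\Sigma) \geq 1$.  Any asymptotic cone of
$\calP(\Sigma)$ is bi-Lipschitz to a CAT(0) space, and its compact
subsets have topological dimension at most $k(\Sigma)$. \qed
\end{theorem}

The first statement holds because $\calP(\Sigma)$ is quasi-isometric to
the Weil--Petersson metric (Brock~\cite{Brock}), which is CAT(0)
(see Wolpert~\cite{Wolpert}).  The second is due to Behrstock and
Minsky~\cite{BM08}.

\begin{definition}
A multicurve $\sigma$ is {\em wide} if $S \setminus \sigma$ has $k(S)$
components of complexity one, called {\em pieces}, and any other
component is a pair of pants.  In this case $|\sigma| = \xi(S) - k(S)$.
\end{definition}

The following facts are elementary; compare~\cite{BrockFarb,
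Bowditch20, Gurieva}.  A curve {\em lies in} a piece if it is
non-peripheral there.

\begin{lemma}
\label{Lem:Wide}
Suppose that $S$ has negative Euler characteristic.  Put $\xi = \xi(S)$
and $k = k(S)$.
\begin{enumerate}
\item The largest number of disjoint non-annular domains in $S$ is $k$.
Wide multicurves exist.
\item If a multicurve $\sigma$ misses $k$ disjoint non-annular domains
then $|\sigma| \leq \xi - k$.  If equality holds then $\sigma$ is wide.
\item If $\xi$ is even then every curve belongs to a wide multicurve.
\item Suppose that $\xi \geq 3$ is odd.  Then every complementary
component of a wide multicurve is a piece.  Every curve either belongs
to a wide multicurve or lies in a piece of one, and no curve does both.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Any $j$ disjoint non-annular domains have at least $j - 1$ distinct
curves in their boundaries.  Adding one curve from each domain shows
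that $2j - 1 \leq \xi$.  Conversely, if $\xi \geq 3$ we may cut off a
one-holed torus or a four-holed sphere along a single curve, lowering
the complexity by two.  Induction gives $k$ disjoint domains of
complexity one.  Cutting the rest into pants gives a wide multicurve.

(2) The components of $S \setminus \sigma$ have total complexity $\xi -
|\sigma|$, and this is at least $k$.  By (1) a component of complexity
$e \geq 2$ contains fewer than $e$ disjoint non-annular domains.  So if
equality holds there is no such component.

(3) The complement of a curve has one or two components, of total
complexity $2k - 1$.  So their values of $k(\cdot)$ sum to $k$.  Choose
a wide multicurve in each.

(4) A wide multicurve $\sigma$ has $k - 1$ curves.  So its dual graph
is a tree, whose vertices are the $k$ pieces.  Thus each curve of
$\sigma$ separates $S$ into two surfaces of odd complexity.  Call such
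a curve {\em odd}.  As in (3), any odd curve belongs to a wide
multicurve.  A separating curve in a piece of $\sigma$ is not odd,
because each of its sides is a pair of pants with at most two surfaces
of odd complexity attached, and so has even complexity.

Now suppose that $b$ is not odd.  It suffices to find a domain $Y$ of
complexity one, containing $b$, whose boundary curves are all odd: we
then add a wide multicurve in each component of $S \setminus Y$.  If
$b$ is non-separating, take $Y$ to be a one-holed torus.  Otherwise
both sides of $b$ have even complexity, and we take $Y$ to be the union
of two pairs of pants adjacent to $b$, one in each side $X$.  If $X$ is
a pair of pants, use $X$.  If not, and $X$ contains a component of
$\bdy S$, use a pair of pants containing that component.  In the
remaining case $X = S_{g,1}$ with $g$ even; use a pair of pants with
complement $S_{1,1} \sqcup S_{g-1,1}$.
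\end{proof}

\section{Products of trees}
\label{Sec:Trees}

Let $\calT$ be the Cayley graph of the free group $F_2$, a four-valent
tree.  Products carry the $\ell^1$ metric.  We begin by showing that
few markings are close to a given one in the pants graph.  A similar
count is made in~\cite{HagenSisto}.

\begin{lemma}
\label{Lem:Count}
For all $\eta > 0$ and $\sL \geq 1$ there are $\epsilon > 0$ and $\sC$
with the following property.  For any $\mu \in \calM(\Sigma)$ and any
$n \geq 0$, at most $\sC e^{\eta n}$ markings $\nu$ satisfy both
$d_\calM(\mu, \nu) \leq \sL n$ and $d_\calP(\mu, \nu) \leq \epsilon n$.
\end{lemma}

\begin{proof}
Put $N = \cc_2(\sL n + 1)$ and $s = \lfloor \cc_2(\epsilon n + 1)
\rfloor$.  By Theorem~\ref{Thm:Hierarchy} any such $\nu$ is reached
from $\mu$ in $s + 1$ stages, some perhaps trivial.  In stage $i$ we
first move to a marking with the same base, at distance at most $\cc_2
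t_i$, and then jump a distance at most $\cc_2$.  Here $t_i \in \NN$ and
$\sum t_i \leq N$.

Apply Lemma~\ref{Lem:Growth} with $\calA$ the current base.  We find
that a stage with parameter $t$ has at most $\sA (t+1)^{\xi(\Sigma)}$
outcomes, for some $\sA = \sA(\Sigma) \geq 1$.  So for any $\theta > 0$
the number of markings $\nu$ is at most
\[
\sum_{t_0 + \cdots + t_s \leq N} \ \prod_{i=0}^s \sA (t_i+1)^{\xi(\Sigma)}
\leq e^{\theta N} \sB^{s+1},
\quad \text{where} \quad
\sB = \sum_{t \geq 0} \sA (t+1)^{\xi(\Sigma)} e^{-\theta t}.
\]
Take $\theta = \eta / (2\cc_2 \sL)$ and then $\epsilon = \eta / (2\cc_2
\log \sB)$.
\end{proof}

Let $\calY$ be the infinite tripod: the graph made of three rays with a
common initial vertex.  Let $o$ be the center of $\calY^j$ and put $|y|
= d(o, y)$.

\begin{proposition}[Random tripods]
\label{Prop:Tripods}
For all $j$ and $\sL$ there are $\epsilon > 0$ and $\sD$ with the
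following property.  Suppose that $f, f' \from \calT^j \to
\calM(\Sigma)$ are $\sL$--regular and that $x \in \calT^j$.  Then there
is an isometric embedding $u \from \calY^j \to \calT^j$, with $u(o) =
x$, so that
\[
d_\calP(fu(y), fu(z)) \geq
\epsilon \big( d(y, z) - \sD \log(2 + |y| + |z|) \big)
\]
for all $y, z \in \calY^j$, and so that the same holds for $f'$.
\end{proposition}

\begin{proof}
Put $\eta = (\log 3)/4j$ and take $\epsilon$ and $\sC$ from
Lemma~\ref{Lem:Count}.  We choose $u = u_1 \times \cdots \times u_j$ at
random.  The map $u_i$ sends the three legs of $\calY$ along three
fixed distinct edges at $x_i$.  After that, all legs continue as
independent non-backtracking random walks.  Every outcome is an
isometric embedding.

Fix $y$ and $z$ at distance $n > 0$.  There is an index $i$ with
$d(y_i, z_i) \geq n/j$, and we may assume that $y_i$ is at least as far
from the center as $z_i$.  Then at least $n/2j$ edges between the
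center and $y_i$ do not lie between the center and $z_i$.  Condition on
$u(z)$.  All but at most one of these edges still contributes a free
choice among three directions.  So each value of $u(y)$ has conditional
probability at most $3^{1 - n/2j} = 3e^{-2\eta n}$.

We always have $d_\calM(fu(y), fu(z)) \leq \sL n$.  So if
$d_\calP(fu(y), fu(z)) \leq \epsilon n$ then, by Lemma~\ref{Lem:Count},
the point $u(y)$ lies in a set of size at most $\sL \sC e^{\eta n}$
determined by $u(z)$.  This has probability at most $3 \sL \sC e^{-\eta
n}$.

The desired inequality is trivial unless $n > \sD \log(2 + |y| + |z|)$.
Thus the probability that it fails for some pair is at most
\[
3 \sL \sC \sum_{y, z \in \calY^j} (2 + |y| + |z|)^{-\eta \sD}.
\]
Since $\calY^j$ has polynomial growth, this is less than $1/2$ when
$\sD$ is large.  The same bound holds for $f'$, so some $u$ works for
both maps.
\end{proof}

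Logarithmic errors disappear under rescaling.  Suppose that $f_n \from
\calT^j \to \calM(\Sigma)$ are $\sL$--regular, that $u_n$ are given by
Proposition~\ref{Prop:Tripods}, and that $r_n \to \infty$.  Divide all
metrics by $r_n$ and take an ultralimit of the maps $\base \circ f_n
\circ u_n$.  The result is a bi-Lipschitz embedding of $\bfY^j$ into an
asymptotic cone of $\calP(\Sigma)$, where $\bfY$ is the union of three
real rays.  We use this twice.

\begin{lemma}
\label{Lem:Rank}
For all $j$, $\sL$ and $\cc$ there is $r$ with the following property.
Suppose that $f \from \calT^j \to \calM(\Sigma)$ is $\sL$--regular,
that $x \in \calT^j$, and that $\calA$ is a finite set of curves.
Suppose that $\diam_Z f(\calB(x, r)) \leq \cc$ for every non-annular
$Z$ cut by a curve of $\calA$.  Then there are $j$ disjoint non-annular
domains missed by all curves of $\calA$.
\end{lemma}

\begin{proof}
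Put the curves of $\calA$ in minimal position.  Let $W_1, \ldots, W_s$
be the components of positive complexity in the complement of a regular
neighborhood of their union.  A non-annular domain is missed by all of
$\calA$ exactly when it is contained in some $W_i$.  So by
Lemma~\ref{Lem:Wide}(1) we must show that $\sum k(W_i) \geq j$.

Apply Theorem~\ref{Thm:Distance}, in $\Sigma$ and in the $W_i$, with
thresholds larger than $\cc$.  It shows that the projection
$\calP(\Sigma) \to \prod \calP(W_i)$ is a quasi-isometric embedding on
the bases of the markings in $f(\calB(x, r))$.  The constants depend
only on $\cc$ and $\Sigma$.

Suppose that there is a counterexample with $r = n$ for every $n$.
After passing to a subsequence the homeomorphism types of the $W_i$ are
constant.  Rescale by $r$.  We obtain a bi-Lipschitz embedding of the
unit ball of $\bfY^j$, and so of a $j$--cube, into a product of
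asymptotic cones of the $\calP(W_i)$.  The image of the cube lies in
the product of its projections.  These are compact, so by
Theorem~\ref{Thm:Cone} their product has dimension at most $\sum
k(W_i)$.  Thus $j \leq \sum k(W_i)$, a contradiction.
\end{proof}

The next proof uses the familiar method of recognizing a point as an
intersection of top-dimensional flats; compare~\cite{KleinerLeeb}.

\begin{proposition}[Parallel maps]
\label{Prop:Parallel}
Suppose that $k \geq k(\Sigma)$.  For every $\sL$ there is $\sD$ with
the following property.  If $f, f' \from \calT^k \to \calM(\Sigma)$ are
$\sL$--regular and $\sup_x d_\calP(f(x), f'(x))$ is finite, then this
supremum is at most $\sD$.
\end{proposition}

\begin{proof}
If not, there are pairs $f_n, f'_n$ whose suprema $r_n$ are finite and
tend to infinity.  Choose $x_n$ attaining the supremum.  Apply
Proposition~\ref{Prop:Tripods} to $f_n$, $f'_n$ and $x_n$, and rescale
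by $r_n$.  We obtain bi-Lipschitz embeddings $g, g' \from \bfY^k \to X$
into an asymptotic cone of $\calP(\Sigma)$.  They are a finite distance
apart and $g(o) \neq g'(o)$.  Give $X$ the CAT(0) metric of
Theorem~\ref{Thm:Cone}.

\begin{claim*}
If $F \cong \RR^k$ is a product of lines in $\bfY^k$ then $g(o) \in
g'(F)$.
\end{claim*}

Suppose not.  Let $B \subset F$ be a cube centered at $o$, and let $H
\from B \times [0,1] \to X$ be the geodesic homotopy from $g$ to $g'$.
Its tracks have length bounded independently of $B$.  So if $B$ is
large then the compact set
\[
A_0 = H \big( (\bdy B \times [0,1]) \cup (B \times \{1\}) \big)
\]
does not contain $g(o)$.  Choose a small open ball $U \subset B$ about
$o$ so that $g(U)$ is disjoint from $A_0$.  Put $A = A_0 \cup g(B)$.
Define $v \from A \to U \cup \{\infty\} \cong S^k$ to be $g^{-1}$ on
$g(U)$ and $\infty$ elsewhere.  This is continuous on each of the
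closed sets $A_0$ and $g(B)$, so it is continuous.  On the sphere
$\bdy(B \times [0,1])$ the map $v \circ H$ has degree $\pm 1$.

The image of $H$ is compact, so it has dimension at most $k$.  Hence
any map from a closed subset to $S^k$ extends over
it~\cite[Theorem~VI.4]{HW}.  Thus $v \circ H$ extends over the ball $B
\times [0,1]$.  This contradiction proves the claim.

The intersection of all such $F$ is $\{o\}$, and $g'$ is injective.  So
the claim gives $g(o) = g'(o)$, a contradiction.
\end{proof}

\section{Wide twist flats are preserved}
\label{Sec:Flats}

In this section and the next we assume that $2 \leq \xi(\Sigma) \leq
\xi(S)$, and we fix an $\sL$--regular map $f \from \calM(S) \to
\calM(\Sigma)$.  A constant is {\em uniform} if it depends only on
$\sL$, $S$ and $\Sigma$.  Put $\xi = \xi(S)$, $k = k(S)$ and $p = \xi -
k$.

For a multicurve $\sigma$ and marking $m$ in $S$, and a domain $Z$ in
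$\Sigma$, define
\[
w_Z(\sigma, m) = \diam_Z f(\Tw(\sigma)\, m) \in \NN \cup \{\infty\}.
\]
As before we write $w_\alpha$ for annuli.  Since $d_\calM(tm, tm') =
d_\calM(m, m')$ for all $t \in \Tw(\sigma)$, Lemma~\ref{Lem:Lipschitz}
gives
\begin{equation}
\label{Eqn:Parallel}
w_Z(\sigma, m) \leq w_Z(\sigma, m') + 2\cc_0(\sL\, d_\calM(m, m') + 1).
\end{equation}
In particular, whether $w_Z(\sigma, m)$ is finite does not depend on
$m$.

\begin{lemma}
\label{Lem:Enough}
Suppose that $m \in \calM(\sigma)$ and that $\calA$ is a finite set of
curves in $\Sigma$.  Suppose that $w_Z(\sigma, m)$ is bounded as $Z$
ranges over the domains other than the annuli about $\calA$.  Then
$w_\alpha(\sigma, m) = \infty$ for at least $|\sigma|$ curves $\alpha
\in \calA$.
\end{lemma}

\begin{proof}
Discard from $\calA$ the curves with $w_\alpha(\sigma, m)$ finite; the
hypothesis still holds.  The set $\{ f(tm) : |t| \leq R \}$ has
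diameter $O(R)$ and its size is at least a constant times
$R^{|\sigma|}$.  Now apply Lemma~\ref{Lem:Growth}.
\end{proof}

\begin{definition}
A multicurve $\sigma$ in $S$ is {\em $\sK$--straight} if there is a
multicurve $\sigma^*$ in $\Sigma$, with $|\sigma^*| = |\sigma|$, so
that $w_Z(\sigma, m) \leq \sK$ for all $m \in \calM(\sigma)$ and all
domains $Z$ other than the annuli about $\sigma^*$.
\end{definition}

By Lemma~\ref{Lem:Enough}, the multicurve $\sigma^*$ is exactly the set
of $\alpha$ with $w_\alpha(\sigma, m) = \infty$.  So it is determined
by $\sigma$.

\begin{lemma}
\label{Lem:Short}
Suppose that $\sigma$ is $\sK$--straight and $m \in \calM(\sigma)$.  If
$\alpha \in \sigma^*$ cuts $Z$ then $d_Z(f(m), \alpha) \leq \sK +
\cc_1$.
\end{lemma}

\begin{proof}
Choose $t \in \Tw(\sigma)$ with $d_\alpha(f(m), f(tm)) > \cc_1$.  As
$\alpha$ cuts $Z$, the domain $Z$ is not an annulus about $\sigma^*$.
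So $d_Z(f(m), f(tm)) \leq \sK$, and Lemma~\ref{Lem:Twisting} applies.
\end{proof}

Suppose that $S \setminus \sigma$ has $j \geq 1$ components of
complexity one and that $m \in \calM(\sigma)$.  In each such component
choose a free group of rank two, generated by powers of the twists
about two crossing curves.  Together these generate a copy of $F_2^j$,
with Cayley graph $\calT^j$.  It commutes with $\Tw(\sigma)$, preserves
$\calM(\sigma)$, and acts freely as it is torsion-free.  There are
finitely many orbits of pairs $(\sigma, m)$, so we may arrange that $x
\mapsto xm$ is uniformly Lipschitz.  Then the maps
\[
f_t \from \calT^j \to \calM(\Sigma), \qquad f_t(x) = f(txm),
\qquad t \in \Tw(\sigma),
\]
are all $\sL'$--regular, for a uniform $\sL'$.

\begin{lemma}
\label{Lem:Persist}
For every $\sK_0$ there is $\sK \geq \sK_0$, depending only on $\sK_0$
and uniform constants, with the following property.  Suppose that $S
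\setminus \sigma$ has $j \geq 1$ components of complexity one.  Suppose
that $w_Z(\sigma, m') \leq \sK_0$ for all $m' \in \calM(\sigma)$ and
all non-annular $Z$.  Let $m \in \calM(\sigma)$, and let $\calA$ be a
finite set of curves $\alpha$ with $w_\alpha(\sigma, m) > \sK$.  Then
there are $j$ disjoint non-annular domains missed by all curves of
$\calA$.
\end{lemma}

\begin{proof}
Take $r$ from Lemma~\ref{Lem:Rank}, for the constants $j$, $\sL'$ and
$\cc = 2(\sK_0 + \cc_1)$.  By~\eqref{Eqn:Parallel} we may choose $\sK$
so that $w_\alpha(\sigma, m) > \sK$ implies $w_\alpha(\sigma, xm) >
2\cc_1$ for all $x \in \calB(1, r) \subset \calT^j$.

Fix such an $x$, a curve $\alpha \in \calA$, and a non-annular $Z$ cut
by $\alpha$.  There is $t \in \Tw(\sigma)$ with $d_\alpha(f(xm),
f(txm)) > \cc_1$.  By hypothesis $d_Z(f(xm), f(txm)) \leq \sK_0$.  So
Lemma~\ref{Lem:Twisting} gives $d_Z(f(xm), \alpha) \leq \sK_0 + \cc_1$.
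Thus $\diam_Z f_1(\calB(1, r)) \leq \cc$, and Lemma~\ref{Lem:Rank}
applies to $f_1$.
\end{proof}

\begin{proposition}
\label{Prop:WideStraight}
We have $\xi(\Sigma) = \xi(S)$.  Every wide multicurve $\sigma$ in $S$
is $\sK$--straight, for a uniform $\sK$, and $\sigma^*$ is wide.
\end{proposition}

\begin{proof}
Fix $m \in \calM(\sigma)$ and $t \in \Tw(\sigma)$.  Every $x \in F_2^k$
commutes with $t$, so $d_\calM(txm, xm) = d_\calM(tm, m)$.  Thus $f_t$
and $f_1$ are a finite distance apart.  As $k \geq k(\Sigma)$,
Proposition~\ref{Prop:Parallel} bounds $d_\calP(f(tm), f(m))$
uniformly.  By Theorem~\ref{Thm:Distance} there is then a uniform
$\sK_0$ with $w_Z(\sigma, m) \leq \sK_0$ for all non-annular $Z$ and
all $m \in \calM(\sigma)$.

Take $\sK$ from Lemma~\ref{Lem:Persist} and put
\[
\calA(m) = \{ \alpha : w_\alpha(\sigma, m) > \sK \}.
\]
Any finite subset of $\calA(m)$, including the empty set, misses $k$
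disjoint non-annular domains.  So $k(\Sigma) = k$.  If two curves of
$\calA(m)$ crossed then they would fill a further non-annular domain,
disjoint from those $k$.  This is impossible by
Lemma~\ref{Lem:Wide}(1).  So $\calA(m)$ is a multicurve, and
Lemma~\ref{Lem:Wide}(2) gives
\[
|\calA(m)| \leq \xi(\Sigma) - k \leq p.
\]
On the other hand, by Lemma~\ref{Lem:Enough} at least $p$ curves of
$\calA(m)$ have $w_\alpha(\sigma, m) = \infty$.  So equality holds
throughout.  Hence $\xi(\Sigma) = \xi$ and $\calA(m)$ is wide.  Also
$\calA(m)$ is the set of curves with $w_\alpha(\sigma, m) = \infty$, so
it does not depend on $m$.  Take $\sigma^* = \calA(m)$.
\end{proof}

\section{Dehn twists are preserved}
\label{Sec:Twists}

A regular map between two twist flats may rotate or fold them.  So
Proposition~\ref{Prop:WideStraight} does not yet control individual
twists.  To do that we compare flats that share all but one direction.

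\begin{lemma}[Exchange]
\label{Lem:Exchange}
Suppose that $\sigma$ is wide, $a \in \sigma$, and $m \in
\calM(\sigma)$.  Then there is a mapping class $h$, fixing every curve
of $\base(m) \setminus \{a\}$, so that $(h\sigma)^* \neq \sigma^*$ and
$d_\calM(m, hm)$ is uniformly bounded.
\end{lemma}

\begin{proof}
Let $c$ be the transversal of $a$ in $m$ and put $h_n = T_a^n T_c$.
This fixes the other base curves, and $d_\calM(m, h_n m) = O(n + 1)$.
Suppose that $(h_n\sigma)^* = \sigma^*$ for all $0 \leq n \leq R$,
where $R \geq 1$.  It suffices to bound $R$ uniformly.  Consider
\[
X = \{ h_n t m : 0 \leq n \leq R,\ t \in \Tw(\sigma),\ |t| \leq R \}.
\]
This set has diameter $O(R)$.  The curve $T_c(a)$ crosses $a$, so the
curves $h_n t(a) = T_a^n T_c(a)$ are distinct for distinct $n$.  Thus
the elements $h_n t$ are distinct.  Since stabilizers of markings have
bounded order, $|f(X)|$ is at least a uniform constant times $R^{p+1}$.

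Now let $Z$ be any domain other than the annuli about $\sigma^*$.  The
set $h_n \Tw(\sigma)\, m = \Tw(h_n\sigma)\, h_n m$ is a twist flat for
$h_n\sigma$.  So, by Proposition~\ref{Prop:WideStraight}, its image has
$Z$--diameter at most $\sK$.  It contains $h_n m$, which lies at the
uniformly bounded distance $d_\calM(T_c m, m)$ from $T_a^n m \in
\Tw(\sigma)\, m$.  The image of the latter flat also has $Z$--diameter
at most $\sK$.  Hence $\diam_Z f(X)$ is uniformly bounded,
independently of $R$.  Lemma~\ref{Lem:Growth} gives $|f(X)| = O(R^p)$,
and this bounds $R$.
\end{proof}

When $\{a\}$ is straight we write $\{a\}^* = \{a^*\}$.

\begin{proposition}
\label{Prop:WideCurves}
Suppose that $\sigma$ is wide.  Then every $a \in \sigma$ is straight,
with a uniform constant, and $\sigma^* = \{ a^* : a \in \sigma \}$.
\end{proposition}

\begin{proof}
Fix $a \in \sigma$ and $m \in \calM(\sigma)$, and take $h$ from
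Lemma~\ref{Lem:Exchange}.  The multicurve $\sigma_a = \sigma \setminus
\{a\}$ is contained in both $\sigma$ and $h\sigma$.  By
Proposition~\ref{Prop:WideStraight} and~\eqref{Eqn:Parallel} there is a
uniform $\sK_1 \geq \sK$ so that $w_Z(\sigma_a, m) \leq \sK_1$, unless
$Z$ is an annulus about $\sigma^* \cap (h\sigma)^*$.  This intersection
has at most $p - 1$ curves.  By Lemma~\ref{Lem:Enough} it has exactly
$p - 1$, and these are the curves with $w_\alpha(\sigma_a, m) =
\infty$.  So the remaining curve of $\sigma^*$ does not depend on $m$;
call it $\hat a$.  We have shown that
\begin{equation}
\label{Eqn:Private}
w_{\hat a}(\sigma_a, m) \leq \sK_1
\quad \text{for all } m \in \calM(\sigma).
\end{equation}

Suppose that $a, b \in \sigma$ are distinct and $\hat a = \hat b$.  Any
$t \in \Tw(\sigma)$ is a product of an element of $\Tw(\sigma_a)$ and
one of $\Tw(\sigma_b)$.  Applying~\eqref{Eqn:Private} twice gives
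$d_{\hat a}(f(tm), f(m)) \leq 2\sK_1$.  This contradicts $w_{\hat
a}(\sigma, m) = \infty$.  So $a \mapsto \hat a$ is a bijection from
$\sigma$ to $\sigma^*$.

If $b \neq a$ then $T_a \in \Tw(\sigma_b)$, so $w_{\hat b}(a, m) \leq
\sK_1$.  Therefore $w_Z(a, m) \leq \sK_1$ for all $m \in \calM(\sigma)$
and all $Z$ other than the annulus about $\hat a$.  By
Lemma~\ref{Lem:Enough}, the curve $\hat a$ is the only one with
$w_\alpha(a, m) = \infty$.  So it depends on $a$ and not on $\sigma$.

Finally, there are finitely many orbits of pairs $(a, m)$ with $a \in
\base(m)$.  So any $m \in \calM(a)$ is uniformly close to
$\calM(\sigma')$ for some wide $\sigma'$ containing $a$.
By~\eqref{Eqn:Parallel} the curve $a$ is straight, with $a^* = \hat a$.
\end{proof}

When $\xi$ is odd, some curves belong to no wide multicurve.

\begin{proposition}
\label{Prop:AllCurves}
Every curve $b$ in $S$ is straight, with a uniform constant.
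\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:Wide} and Proposition~\ref{Prop:WideCurves} we may
assume that $\xi$ is odd and that $b$ lies in a piece of a wide
multicurve $\sigma$.  Put $\rho = \sigma \cup \{b\}$ and fix $m \in
\calM(\rho)$.

For each $a \in \sigma$ take $h$ from Lemma~\ref{Lem:Exchange} and put
$a' = h(a)$.  By Proposition~\ref{Prop:WideCurves} the multicurve
$(h\sigma)^*$ is obtained from $\sigma^*$ by replacing $a^*$ with
$(a')^*$.  So $(a')^*$ is not in $\sigma^*$, and it crosses no curve of
$\sigma^* \setminus \{a^*\}$.  As it belongs to a wide multicurve,
Lemma~\ref{Lem:Wide}(4) shows that it does not lie in a piece of
$\sigma^*$.  Hence $(a')^*$ crosses $a^*$.

Note that $h$ fixes $b$, so $b$ and $a'$ are both base curves of $hm$.
Thus, for every $n$, the marking $T_b^n m$ lies in $\calM(a)$ and is
uniformly close to $T_b^n h m \in \calM(a')$.  Put $\Gamma = \{ a^*,
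(a')^* : a \in \sigma \}$.  If $\gamma \in \Gamma$ cuts $Z$ then
Lemma~\ref{Lem:Short} bounds $d_Z(f(T_b^n m), \gamma)$ uniformly.  So
there is a uniform $\sK_2$ with
\[
w_Z(b, m) \leq \sK_2
\quad \text{whenever some curve of $\Gamma$ cuts $Z$}.
\]

We now list the domains missed by $\Gamma$.  They miss $\sigma^*$, so
they are pieces of $\sigma^*$, annuli about $\sigma^*$, or annuli about
curves in the pieces.  The annulus about $a^*$ is cut by $(a')^*$.
Each piece has some $a^*$ in its boundary, and so meets $(a')^*$ in
essential arcs.  In a surface of complexity one only one curve is
disjoint from a given essential arc.  We deduce:
\begin{itemize}
\item[$(\dagger)$]
the domains with $w_Z(b, m) > \sK_2$ are annuli whose cores lie in
distinct pieces of $\sigma^*$.
\end{itemize}

This holds for all $m \in \calM(\rho)$.  Since $\Tw(\rho)$ is the
product of $\Tw(\sigma)$ and $\Tw(b)$, there is a uniform $\sK_0 \geq
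\sK_2$ with $w_Z(\rho, m) \leq \sK_0$ for all non-annular $Z$ and all
$m \in \calM(\rho)$.  The complement of $\rho$ has $k - 1 \geq 1$
components of complexity one.  Let $\sK_3 \geq \sK_0$ be the constant
provided by Lemma~\ref{Lem:Persist}.

Suppose that $w_\alpha(b, m)$ and $w_\beta(b, m)$ both exceed $\sK_3$,
for distinct curves $\alpha$ and $\beta$.  Every curve $\gamma$ of
$\calA = \sigma^* \cup \{\alpha, \beta\}$ then has $w_\gamma(\rho, m) >
\sK_3$.  By Lemma~\ref{Lem:Persist} the set $\calA$ misses $k - 1$
disjoint non-annular domains.  But by $(\dagger)$ it misses only $k -
2$ of the pieces of $\sigma^*$, a contradiction.

So $w_Z(b, m) \leq \sK_3$ for all $Z$ with the exception of at most one
annulus.  By Lemma~\ref{Lem:Enough} there is an exception, and there
$w_Z(b, m) = \infty$.  So its core $b^*$ depends on neither $m$ nor
$\sigma$.  As before, any marking in $\calM(b)$ is uniformly close to
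$\calM(\sigma' \cup \{b\})$ for some wide $\sigma'$ having $b$ in a
piece.  Now~\eqref{Eqn:Parallel} shows that $b$ is straight.
\end{proof}

\begin{corollary}
\label{Cor:Edge}
If $a$ and $b$ are adjacent in $\calC(S)$ then $a^*$ and $b^*$ are
adjacent in $\calC(\Sigma)$.
\end{corollary}

\begin{proof}
Choose $m \in \calM(\{a, b\})$.  Suppose that $a^* = b^*$.  Applying
straightness of $a$ and then of $b$ bounds $w_Z(\{a, b\}, m)$ for all
$Z$ other than the annulus about $a^*$.  This contradicts
Lemma~\ref{Lem:Enough}.  Suppose instead that $a^*$ crosses $b^*$.  The
markings $T_a^n m$ lie in $\calM(b)$, so Lemma~\ref{Lem:Short} bounds
$d_{a^*}(f(T_a^n m), b^*)$.  This contradicts $w_{a^*}(a, m) = \infty$.
\end{proof}

\section{Rigidity of regular maps of markings}

\begin{proposition}
\label{Prop:Iso}
Suppose that $2 \leq \xi(\Sigma) \leq \xi(S)$ and that $f \from
\calM(S) \to \calM(\Sigma)$ is $\sL$--regular.  Then there is a
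simplicial isomorphism $\tau \from \calC(S) \to \calC(\Sigma)$ and a
constant $\sK = \sK(\sL, S, \Sigma)$ so that $d_Z(f(m), \tau(a)) \leq
\sK$ whenever $a \in \base(m)$ and $\tau(a)$ cuts $Z$.
\end{proposition}

\begin{proof}
Put $\tau(a) = a^*$.  The complexities agree by
Proposition~\ref{Prop:WideStraight}, and $\tau$ preserves edges by
Corollary~\ref{Cor:Edge}.  So $\tau$ is an isomorphism by
Theorem~\ref{Thm:Edge}.  The estimate follows from
Proposition~\ref{Prop:AllCurves} and Lemma~\ref{Lem:Short}.
\end{proof}

\begin{theorem}
\label{Thm:Markings}
Suppose that $2 \leq \xi(\Sigma) \leq \xi(S)$ and that $f \from
\calM(S) \to \calM(\Sigma)$ is regular.  Then $f$ is a quasi-isometry
and $\calC(S)$ is isomorphic to $\calC(\Sigma)$.  If neither surface is
$S_{1,2}$, and $\{S, \Sigma\} \neq \{S_{0,6}, S_2\}$, then $f$ is
bounded distance from the map induced by a homeomorphism $S \to
\Sigma$.
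\end{theorem}

\begin{proof}
Take $\tau$ from Proposition~\ref{Prop:Iso}.  Outside of the listed
cases, Theorem~\ref{Thm:IKL} shows that $\tau$ is induced by a
homeomorphism $h$.  Fix a marking $m$ and a domain $Z \subseteq
\Sigma$.  There is a marking $m'$, equal to $m$ or one flip away from
it, having a base curve $a$ so that $h(a)$ cuts $Z$.  Both $f(m')$ and
$h(m')$ project near $h(a)$ in $\calC(Z)$.  So $d_Z(f(m), h(m))$ is
uniformly bounded.  Theorem~\ref{Thm:Distance} now bounds
$d_\calM(f(m), h(m))$ uniformly.  In particular $f$ is a
quasi-isometry.

For the remaining cases, recall that the hyperelliptic involution makes
$\MCG(S_{1,2})$ quasi-isometric to $\MCG(S_{0,5})$, and $\MCG(S_2)$
quasi-isometric to $\MCG(S_{0,6})$; see~\cite{BirmanHilden, Luo}.
Composing with these quasi-isometries turns $f$ into a regular self-map
of $\calM(S_{0,5})$ or $\calM(S_{0,6})$.  This is a quasi-isometry by
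the first paragraph, so $f$ is one as well.
\end{proof}

\section{From curves to markings}

We first strengthen the connectivity of shells, so as to avoid several
bounded sets at once by a path of controlled length.

\begin{lemma}[Detours]
\label{Lem:Detour}
Suppose that $\xi(S) \geq 2$.  For every $N$ there is $\sR$ with the
following property.  For any finite set $X$ of curves there is $\ell =
\ell(X, N)$ so that, if $B \subset \calC(S)$ is a union of at most $N$
sets of diameter at most $N$, then any $x, y \in X$ further than $\sR$
from $B$ are joined by a path of length at most $\ell$ disjoint from
$B$.
\end{lemma}

\begin{proof}
Let $E$ be a set of at most $N$ curves.  Start with $E' = E$ and $r =
N$.  Whenever two points of $E'$ are within $2r + \shell + 1$ of each
other, discard one of them and replace $r$ by $3r + \shell + 1$.  This
process stops with $r \leq \sR$, for some $\sR = \sR(N, S)$.  At every
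stage the $r$--neighborhood of $E'$ contains the $N$--neighborhood of
$E$.

Suppose that $x$ and $y$ are further than $\sR$ from $E$, and join them
by any path.  Each time it enters a ball $\calB(z, r)$, with $z \in
E'$, reroute it through the vertices at distance between $r + 1$ and $r
+ 1 + \shell$ from $z$, using Theorem~\ref{Thm:Shell}.  These vertices
are further than $r$ from all of $E'$.  So $x$ and $y$ are joined
outside of the $N$--neighborhood of $E$.

Now define finite sets of curves $X = X_0 \subset X_1 \subset \cdots
\subset X_{N+1}$.  To get $X_{i+1}$, add to $X_i$ one such path for
each $E \subset X_i$ with $|E| \leq N$ and each pair $x, y \in X$
further than $\sR$ from $E$.  Put $\ell = |X_{N+1}|$.

Write $B = B_1 \cup \cdots \cup B_N$.  The number of $B_j$ meeting
$X_i$ is non-decreasing in $i$.  So for some $i \leq N$ the same $B_j$
meet $X_i$ and $X_{i+1}$.  Form $E$ by choosing a point of $X_i \cap
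B_j$ for each of these.  Then $X_{i+1}$ contains a path from $x$ to $y$
outside of the $N$--neighborhood of $E$.  This path avoids the $B_j$
that meet $E$, since they lie in that neighborhood.  It avoids the
others since they are disjoint from $X_{i+1}$.  Removing loops makes
its length at most $\ell$.
\end{proof}

\begin{theorem}
\label{Thm:Induced}
Suppose that $\xi(S), \xi(\Sigma) \geq 2$ and that $\phi \from \calC(S)
\to \calC(\Sigma)$ is regular.  Then there is a regular map $\Phi \from
\calM(S) \to \calM(\Sigma)$ so that $d_\Sigma(\Phi(m), \phi(a))$ is
bounded, over all markings $m$ and all $a \in \base(m)$.
\end{theorem}

\begin{proof}
Let $\qq$ be the Lipschitz constant of $\phi$ and let $\sN$ be its
regularity function.  All bounds below depend only on these and on the
surfaces.  Put $N = \sN(\qq + 1)$ and take $\sR$ from
Lemma~\ref{Lem:Detour}.

For each marking $m$ choose a list $X(m)$ of $3^N$ curves, any two
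being further than $2\sR + N$ apart.  As usual we choose once for each
orbit and translate.  Then the sets $X(m) \cup X(m')$, for adjacent $m$
and $m'$, fall into finitely many orbits.  So one constant $\ell$ in
Lemma~\ref{Lem:Detour} serves for all of them.  Also, $X(m)$ lies a
bounded distance from $\base(m)$.

Label the leaves of a rooted ternary tree of height $N$ by markings of
$\Sigma$: for each $x \in X(m)$ use a marking with $\phi(x)$ in its
base.  Label every other node by a centroid of the labels of its three
children (Theorem~\ref{Thm:Centroid}).  Define $\Phi(m)$ to be the
label of the root.  The leaves project near $\phi(\base(m))$ in
$\calC(\Sigma)$, and so the root does as well.  This is the desired
bound on $d_\Sigma(\Phi(m), \phi(a))$.

\begin{claim*}
The map $\Phi$ is Lipschitz.
\end{claim*}

Let $m$ and $m'$ be adjacent.  By Theorem~\ref{Thm:Distance} it
suffices to bound $d_Z(\Phi(m), \Phi(m'))$ for all domains $Z$.  For $Z
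= \Sigma$ this follows from the above.  Otherwise let $\omega$ be a
curve of $\Sigma$ in $\bdy Z$, and put $B = \phi^{-1}(\calB(\omega, \qq
+ 1))$.  If $x, y \notin B$ are adjacent then every vertex of a
geodesic from $\phi(x)$ to $\phi(y)$ crosses $\omega$, and so cuts $Z$.
Thus $d_Z(\phi(x), \phi(y)) \leq \cc_0 (\qq + 1)$.

Call a curve of $X(m) \cup X(m')$, and the corresponding leaf, {\em
good} if it is further than $\sR$ from $B$.  The set $B$ is a union of
at most $N$ sets of diameter at most $N$.  So each of the two trees has
at most $N$ bad leaves.  By Lemma~\ref{Lem:Detour} and the previous
paragraph, the projections to $\calC(Z)$ of all good leaves of both
trees form a set $P$ of bounded diameter.

Call any other node good if at least two of its children are good.  A
bad node of height $i$ has at least $2^i$ bad leaves below it.  As $2^N
> N$, both roots are good.  By Theorem~\ref{Thm:Centroid} and induction
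on height, the label of any good node projects a bounded distance from
$P$.  This proves the claim.

It remains to bound the size of the fibers of $\Phi$.  There are
finitely many orbits of markings, so we may restrict to the orbit of a
single marking $m$.  Fix $a \in \base(m)$.  For $\mu \in \calM(\Sigma)$
put
\[
E(\mu) = \{ g \in \MCG(S) : \Phi(gm) = \mu \}.
\]
If $g \in E(\mu)$ then $\phi(ga)$ lies a bounded distance from
$\base(\mu)$.  As $\phi$ is regular there is $N'$, independent of
$\mu$, so that $E(\mu)\, a$ is a union of at most $N'$ sets of diameter
at most $N'$.  Take $R$ from Theorem~\ref{Thm:Acyl}, with $r = N'$, and
fix a mapping class $h$ with $d_S(a, ha) \geq R$.

For $g \in E(\mu)$ we have $d_\calM(ghm, gm) = d_\calM(hm, m)$.  Since
$\Phi$ is Lipschitz, the marking $\nu = \Phi(ghm)$ takes a bounded
number of values.  Sort the elements $g \in E(\mu)$ according to the
value of $\nu$, the part of $E(\mu)\, a$ containing $ga$, and the part
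of $E(\nu)\, a$ containing $gha$.  This gives a bounded number of
classes.  If $g$ and $g'$ are in the same class then $g^{-1} g'$ moves
both $a$ and $ha$ a distance at most $N'$.  So each class has at most
$R$ elements.
\end{proof}

\section{Rigidity of regular maps of curves}

\begin{theorem}
\label{Thm:Main}
Suppose that $2 \leq \xi(\Sigma) \leq \xi(S)$.  Then every regular map
$\phi \from \calC(S) \to \calC(\Sigma)$ is bounded distance from a
simplicial isomorphism.  The bound depends only on the two surfaces,
the Lipschitz constant of $\phi$, and the function $\sN$.
\end{theorem}

\begin{proof}
Let $\Phi$ be the regular map given by Theorem~\ref{Thm:Induced}.  Let
$\tau$ be the isomorphism given by applying Proposition~\ref{Prop:Iso}
to $\Phi$.  For a curve $a$, choose $m \in \calM(a)$.  Then
\[
d_\Sigma(\phi(a), \tau(a)) \leq
d_\Sigma(\phi(a), \Phi(m)) + d_\Sigma(\Phi(m), \tau(a)).
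\]
Theorem~\ref{Thm:Induced} bounds the first term on the right.
Proposition~\ref{Prop:Iso}, with $Z = \Sigma$, bounds the second.  Both
bounds have the stated dependence.
\end{proof}

\appendix
\section{Edge-preserving maps}
\label{App:Edge}

A map of curve complexes is {\em edge-preserving} if it takes adjacent
curves to adjacent, and so distinct, curves.

\begin{theorem}
\label{Thm:Edge}
Suppose that $\xi(S) = \xi(\Sigma) \geq 2$.  Then every edge-preserving
map $\tau \from \calC(S) \to \calC(\Sigma)$ is an isomorphism.
\end{theorem}

\begin{remark}
Shackleton~\cite{Shackleton} treats injective maps.  Hern\'andez
Hern\'andez~\cite{HH16, HH23} and Irmak~\cite{Irmak} treat
edge-preserving self-maps, and the former also treats maps between
different surfaces under restrictions on their type.  To cover all
pairs at once we give a reduction to a single known case.
\end{remark}

That case is the following: every edge-preserving self-map of
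$\calC(S_{0,5})$ is induced by a homeomorphism~\cite{Irmak}.  Recall
that $\calC(S_{0,5}) \cong \calC(S_{1,2})$ is a connected graph
containing a cycle of length five.  It has no embedded cycle of length
four, since two distinct curves have at most one common neighbor.  We
also use Harer's theorem~\cite{Harer} that the curve complex is simply
connected in complexity at least three.

\begin{proof}[Proof of Theorem~\ref{Thm:Edge}]
For a multicurve $\sigma$ let $\Lk(\sigma)$ be its link, and put $e =
\xi(S) - |\sigma|$.  The link is the join of the curve complexes of the
components of $S \setminus \sigma$, where a component of complexity one
contributes an infinite discrete set.  The map $\tau$ restricts to
$\tau_\sigma \from \Lk(\sigma) \to \Lk(\tau\sigma)$, and $\tau\sigma$
has the same value of $e$.  We show that $\tau_\sigma$ is an
isomorphism whenever $e \geq 1$.  The theorem is the case $\sigma =
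\emptyset$.

When $e = 2$, a link is either a copy of $\calC(S_{0,5})$ or a complete
bipartite graph.  Suppose first that $\Lk(\sigma)$ is a copy of
$\calC(S_{0,5})$.  It contains an odd cycle, so $\Lk(\tau\sigma)$ is
not bipartite.  Thus $\tau_\sigma$ is an isomorphism by Irmak's
theorem.

Next suppose that $e = 1$.  Choose $a \in \sigma$ in the boundary of
the component of complexity one.  The previous paragraph applies to
$\sigma \setminus \{a\}$.  Restricting to the link of $a$ shows that
$\tau_\sigma$ is a bijection.

Now suppose that $e = 2$ and $\Lk(\sigma)$ is complete bipartite.  By
the case $e = 1$, the map $\tau_\sigma$ is a bijection on the link of
each vertex.  So $\Lk(\tau\sigma)$ contains an embedded cycle of length
four, and is complete bipartite.  The two sides of $\Lk(\sigma)$ are
links of vertices, so they map bijectively to the two sides of
$\Lk(\tau\sigma)$.

Finally suppose that $e \geq 3$.  By induction $\tau_\sigma$ is an
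isomorphism on the link of each vertex.  Its domain and target are
connected, so it is a covering map.  The target is either the curve
complex of a surface of complexity $e$, or the join of a connected
complex with a non-empty one.  In both cases it is simply connected.
So $\tau_\sigma$ is an isomorphism.
\end{proof}

\end{document}
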